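\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\CC}{\mathbb C}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prb}[thm]{Problem}
\newtheorem{dfn}[thm]{Definition}
\floatstyle{boxed}\newfloat{Algorithm}{ht}{alg}

\title{The least degree of an equation for border rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lower bound on the border rank of a tensor is certified by a polynomial that vanishes on all tensors of rank at most $r$. We ask how small the degree of such a polynomial can be. The classical lower bound is $r+1$, and to our knowledge no general superlinear bound was known.

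We determine the least degree up to a constant factor whenever $r$ is a constant fraction of the generic rank. For tensors of any fixed order $d\ge3$ and side length $n$ it is $\Theta(n^d)$, and the same holds for Waring rank. For $n\times n\times n$ tensors we prove that the degree always exceeds $r^2/(16n)$, and that it is at least $(r/6)^{5/4}$ once $r\ge100\,n\ln n$. An upper bound of $O(r^{3/2})$ comes from counting, and the exact exponent for $n\ll r\ll n^2$ remains open. As a consequence, equations of degree $O(r)$ cannot improve on flattenings by more than a constant factor. Also, there are no occurrence or multiplicity obstructions of low degree.

The proofs resemble in outline the method by which B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson analyzed tensor scaling. We run a greedy procedure and use highest weight vectors, viewed as carriers of quantum marginals, to show that every step makes progress.
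\end{abstract}

\tableofcontents

\section{Introduction and summary of results}

\subsection{Equations for border rank}

We start with four questions from different areas.

\begin{enumerate}
\item \textbf{Algebraic complexity:} How simple can a polynomial be that certifies a superlinear lower bound on the border rank of an $n\times n\times n$ tensor?
\item \textbf{Algebraic geometry:} In which degree does the ideal of a secant variety of a Segre or Veronese variety begin?
\item \textbf{Representation theory:} Up to which degree are the multiplicities in the coordinate ring of such a secant variety of a three-factor Segre variety all equal to Kronecker coefficients?
\item \textbf{Quantum information:} How many copies of a pure state does a measurement need if it must always accept superpositions of $r$ product states, but must sometimes reject some other state?
\end{enumerate}

All four are governed by one number: the least degree of a nonzero polynomial that vanishes on every tensor of rank at most $r$. For matrices this number is $r+1$, and it is attained by minors. For tensors it is still $r+1$ while $r$ is small, since a tensor can be flattened into a matrix. However, the rank of a tensor can be far larger than the size of any flattening. This paper is about that range.

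\subsection{The setting}

Let $V=\CC^{n_1}\ot\dots\ot\CC^{n_d}$ with $d\ge3$, and let $G=\GL(n_1)\times\dots\times\GL(n_d)$. Unless we say otherwise, all $n_i$ are equal to $n$. A tensor has \emph{rank one} if it is of the form $a_1\ot\dots\ot a_d$. We write $\sigma_r\subseteq V$ for the closure of the set of sums of $r$ such tensors. The \emph{border rank} of $T$ is the least $r$ with $T\in\sigma_r$.

In the \emph{symmetric case}, $V=\Sym^d\CC^n$ and the tensors of rank one are the powers $a^{\ot d}$. The same definitions then give the border Waring rank.

An \emph{equation} for $\sigma_r$ is a nonzero polynomial on $V$ that vanishes on $\sigma_r$. Since $\sigma_r$ is a cone, the nonzero homogeneous parts of an equation are again equations. From now on all polynomials are homogeneous.

\begin{prb}[Least degree]\label{prb:degree}
For $\sigma_r\ne V$, determine the least degree $\delta(r)$ of an equation for $\sigma_r$.
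\end{prb}

The natural scale for $r$ comes from counting parameters. Put
\[
r_*=\frac{n^{d-1}}d\quad\text{for tensors},\qquad
r_*=\frac1n\binom{n+d-1}{d}\quad\text{in the symmetric case}.
\]
For fixed $d$ and $n\to\infty$, a generic tensor has rank $(1+o(1))r_*$~\cite{Lic85,AOP09,AH95}. We use this fact only to interpret the results.

\subsection{Prior work}

The inequality $\delta(r)\ge r+1$ is classical. Landsberg and Manivel~\cite{LM04} use it as the starting point of their study of the ideal of $\sigma_r$, and they describe the part of degree $r+1$ by prolongation (see also~\cite{SS09}). Better bounds are known in some individual formats, through computation. Hauenstein, Ikenmeyer and Landsberg~\cite{HIL13} found $\delta(6)=19$ in format $4\times4\times4$, and gave numerical evidence that $\delta(18)\ge187000$ in format $7\times7\times7$. Lower bounds on $\delta(r)$ are also the input to a method of Kaski and Micha{\l}ek for bounding asymptotic rank~\cite{KM25,Lee26}. We are not aware of an earlier lower bound that is superlinear in $r$ and holds for general $n$.

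In the other direction, Kumar and Volk~\cite{KV22} showed by a dimension count that $\delta(r)$ is polynomial in $n$ when $r$ is a small constant fraction of $r_*$.

The best understood explicit equations are minors of matrices that depend linearly on the tensor, such as those of Strassen~\cite{Str83} and of Landsberg and Ottaviani~\cite{LO15}. For fixed $d$, equations of this shape cannot certify more than $O(n^{\lfloor d/2\rfloor})$~\cite{EGOW18,Gal17,Buc26}. Likewise, the chromatic criterion that B\"urgisser and Ikenmeyer apply to single highest weight vectors~\cite{BI13} stops at a bound linear in $n$. These barriers concern the form of an equation, and recent nonlinear constructions escape the barrier for linear flattenings~\cite{DM26,Lov26}. Our bounds assume nothing about an equation except its degree.

Our method has a parallel in a paper on a different subject. B\"urgisser, Franks, Garg, Oliveira, Walter and Wigderson~\cite{BFGOWW18} gave an algorithm that scales a tensor to prescribed marginals, and they proved its convergence with highest weight vectors. They do not consider equations for border rank. We explain in Section~\ref{sec:overview} the resemblance to their work.

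\subsection{Summary of results}

Our main result solves Problem~\ref{prb:degree}, up to a constant factor, for every constant fraction of the generic rank.

\begin{thm}[Least degree]\label{thm:main}
Fix $d\ge3$ and $0<\eps<1/2$. For tensors, and also in the symmetric case,
\[
\delta(r)=\Theta(n^d)\qquad\text{whenever}\qquad \eps r_*\le r\le(1-\eps)r_*.
\]
Moreover, $\delta(r)=O(r^{d/(d-1)})$ for all $1\le r\le(1-\eps)r_*$. The implied constants depend only on $d$ and $\eps$.
\end{thm}

In this range the bound $r+1$ has order $n^{d-1}$. The lower bound in Theorem~\ref{thm:main} is a special case of the following inequality, which holds for all $r$.

\begin{thm}[Degree versus rank]\label{thm:general}
Let $d\ge3$, $p=\lceil d/2\rceil$ and $q=\lfloor d/2\rfloor$. For tensors, and also in the symmetric case, an equation of degree $D$ for $\sigma_r$ satisfies
\[
r<\frac Dn+60\,\bigl(n^qD^{p-1}\bigr)^{1/p}.
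\]
\end{thm}

For tensors of order three we prove a second inequality, which is stronger when $r$ is only slightly superlinear.

\begin{thm}[Order three]\label{thm:three}
An equation of degree $D$ for $\sigma_r\subseteq\CC^n\ot\CC^n\ot\CC^n$ satisfies both
\begin{equation}\label{eq:three}
r<4\sqrt{nD}\qquad\text{and}\qquad r<25\,n\ln(1+D/n)+3D^{4/5}.
\end{equation}
In particular $\delta(r)>r^2/(16n)$. If $n\ge2$ and $r\ge100\,n\ln n$, then also $\delta(r)\ge(r/6)^{5/4}$.
\end{thm}

We record three consequences. The first says how far equations of linear degree can reach. Minors of a flattening are equations of degree $r+1$ for every $r<n^q$, so the order of magnitude below is optimal.

\begin{cor}[Linear degree]\label{cor:linear}
Let $C\ge1$ and $n\ge2C$. If $\sigma_r$ has an equation of degree at most $Cr$, then $r<120^pC^{p-1}n^q$.
\end{cor}

The second concerns geometric complexity theory~\cite{BI11,BI13}. A \emph{multiplicity obstruction} of degree $D$ against $T\in\sigma_r$ is an irreducible representation of $G$ that occurs more often in $\CC[\overline{G\cdot T}]_D$ than in $\CC[\sigma_r]_D$. It is an \emph{occurrence obstruction} if it does not occur in the latter at all.

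\begin{cor}[No obstructions of low degree]\label{cor:gct}
Let $d=3$, and suppose that one of the inequalities in \eqref{eq:three} fails. Then all multiplicities in $\CC[\sigma_r]_D$ are equal to the Kronecker coefficients, and no tensor has an occurrence or multiplicity obstruction of degree $D$.
\end{cor}

For example, fix $\eta>0$. An equation or obstruction showing that $t\times t$ matrix multiplication has border rank above $t^{2+\eta}$ must have degree $\Omega(t^{5/2+5\eta/4})$.

\begin{cor}[Testing tensor rank]\label{cor:test}
Suppose that a measurement on $D<\delta(r)$ copies of a pure state accepts every state of rank at most $r$ with probability one. Then it accepts every pure state with probability one.
\end{cor}

\subsection{Simple example: equations of degree \texorpdfstring{$r+1$}{r+1}}\label{sec:example}

Let $d=3$, and suppose that $f$ is an equation of degree $r+1$ for $\sigma_r$. We sketch why $r\le3n$.

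Differentiating along a tensor $x$ of rank one turns an equation for $\sigma_r$ into a polynomial that vanishes on $\sigma_{r-1}$. So does differentiating twice along the same $x$. As $\delta(r-1)\ge r$, we must have $\partial_x^2f=0$ for all such $x$.

View $f$ as a symmetric tensor $w\in V^{\ot(r+1)}$. Fix two of the $r+1$ copies of $V$, and let $F_i$ exchange their $i$-th factors. The condition on $f$ reads $(1+F_1)(1+F_2)(1+F_3)w=0$. By symmetry $F_1F_2F_3w=w$, so this simplifies to
\[
(1+F_1+F_2+F_3)\,w=0.
\]

If $w$ were a power $X^{\ot(r+1)}$ of a unit vector, then $\ip w{F_iw}$ would be the purity of the $i$-th marginal of $X$, which is positive. For a general symmetric unit vector it can be negative, but it is at least $-n/r$. The reason is that the highest weights of polynomials on $V$ have at most $n$ rows (Lemma~\ref{lem:swap}). Hence $1-3n/r\le0$, as claimed.

\subsection{Techniques and proof overview}\label{sec:overview}

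To show that a polynomial is not an equation for $\sigma_r$, we look for $r$ tensors of rank one on whose span it does not vanish. We choose them greedily.

\begin{dfn}[Rank-one degree]
For a nonzero polynomial $f$, let $\rho(f)$ be the largest $m$ such that $\partial_x^mf\ne0$ for some $x$ of rank one.
\end{dfn}

The tensors of rank one span $V$, so $\rho(f)\ge1$ for nonconstant $f$.

\begin{Algorithm}[ht]
\textbf{Input:} A nonzero homogeneous polynomial $f$ on $V$.\\[1ex]
\textbf{Output:} Tensors $x_1,\dots,x_s$ of rank one such that $f$ is not identically zero on their span.
\begin{enumerate}
\item Set $f_0:=f$ and $s:=0$.
\item While $f_s$ is not constant, repeat the following:
\begin{itemize}
\item Put $m:=\rho(f_s)$, and choose $x_{s+1}$ of rank one with $\partial_{x_{s+1}}^mf_s\ne0$.
\item Set $f_{s+1}:=\partial_{x_{s+1}}^mf_s$ and increase $s$ by one.
\end{itemize}
\item Output $x_1,\dots,x_s$.
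\end{enumerate}
\caption{Peeling. It serves as a device in the proofs, and we do not claim that it is efficient.}\label{alg:peel}
\end{Algorithm}

The analysis has three steps, in the manner of~\cite{BFGOWW18}. The potential is $\psi(\deg f_s)$ for a suitable concave function $\psi$.

\begin{enumerate}
\item{} [\textbf{Upper bound}] The potential starts at $\psi(D)$.
\item{} [\textbf{Progress per step}] Every iteration lowers it by at least one.
\item{} [\textbf{Lower bound}] It never becomes negative.
\end{enumerate}

Using only $\rho\ge1$ recovers $\delta(r)\ge r+1$. All the work lies in showing that a polynomial of large degree has large rank-one degree.

The key idea of~\cite{BFGOWW18} is that one can control an iterative process through a highest weight vector without ever computing that vector. It suffices to know its weight, which plays the role of the spectra of the marginals, and to know that it is assembled from determinants, one for each column of the Young diagrams. Similar information appears in our two progress bounds. Write $m=\rho(f)$ and let $d=3$.

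\paragraph{Few rows.} Select $m$ of the $D$ copies of $V$ and place them in a common direction of rank one. Since $m$ is maximal, no other copy can join them. We expand this statement into exchange operators, as in Section~\ref{sec:example}. Each exchange operator is a marginal of the remaining copies, and is therefore almost positive. The troublesome term exchanges two factors at once. It is controlled because the joint marginal of two parties has the same spectrum as the marginal of the third. The result is $D=O(m^2n)$.

\paragraph{Few columns.} If the three diagrams have at most $c$ columns each, then every copy of $V$ lies in a triple of determinants, that is, at a point of $[c]^3$. The resulting function of $D$ points is alternating. If $D>3mc^2$, then $m+1$ of the points lie on a diagonal line. A rearrangement argument shows that these $m+1$ copies can be placed in a common direction without cancellation.

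\medskip
The first bound implies that only $O(m^2)$ columns can be tall. Removing the other columns and applying the second bound gives $D=O(mn+m^5)$.

Several ingredients are known in other contexts. The passage from $\sigma_r$ to $\sigma_{r-1}$ by differentiation is prolongation~\cite{LM04,SS09}. The computation in Section~\ref{sec:example} is a form of Kostant's description of the quadrics through a highest weight orbit by the Casimir operator (see~\cite{Lan12}). Bounds on sums of transpositions are a standard tool for the monogamy of Werner states~\cite{JV13}. Point configurations in $[c]^3$ are used for Kronecker coefficients in~\cite{BI13,IMW17}, and chains appear as initial terms for secant varieties in~\cite{SS06}. Our upper bound is the counting argument of~\cite{KV22}, applied in a subformat of the right size. The new ingredients are the two progress bounds and their combination.

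\subsection{Conclusions and open problems}

The order of $\delta(r)$ is now known at both ends of the range. For $d=3$ it is $r+1$ when $r<n$, and it is $\Theta(n^3)$ when $r$ is a constant fraction of $n^2/3$. We do not determine it in between, and our results do not limit equations of high degree.

\begin{itemize}
\item For $100\,n\ln n\le r\le(1-\eps)n^2/3$, we place $\delta(r)$ between $\Omega(\max\{r^{5/4},r^2/n\})$ and $O(r^{3/2})$. Is the upper bound tight? Replacing $m^5$ by $O(m^3)$ in Proposition~\ref{prp:second} would show that it is, for $r\ge Cn\ln n$.
\item Is there a constant $C$ for which $\delta(Cn)$ is already superlinear in $n$?
\item Can occurrence obstructions of unrestricted degree prove superlinear lower bounds?
\item Our first progress bound uses positivity. Does it hold in positive characteristic?
\end{itemize}

\subsection{Roadmap of the paper}

Section~\ref{sec:hw} collects the representation theory. Section~\ref{sec:analysis} analyzes Algorithm~\ref{alg:peel} with the first progress bound, and Section~\ref{sec:columns} proves the second. Section~\ref{sec:upper} gives the upper bound and deduces Theorem~\ref{thm:main} and the corollaries. Section~\ref{sec:sym} extends the first progress bound to the symmetric case.

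\section{Highest weight theory}\label{sec:hw}

Section~\ref{sec:types} fixes notation and recalls standard facts, for which we refer to~\cite{FH91,OV96}. Sections~\ref{sec:marginals} and~\ref{sec:trim} derive two lemmas from them.

\subsection{Polynomials and their types}\label{sec:types}

For a partition $\nu$ of $D$, let $[\nu]$ be the corresponding irreducible representation of $S_D$, and let $\ell(\nu)$ be its number of rows. We use the following facts.

\begin{itemize}
\item \textbf{Schur--Weyl duality.} We have $(\CC^n)^{\ot D}=\bigoplus_{\ell(\nu)\le n}S_\nu(\CC^n)\ot[\nu]$, where $S_\nu(\CC^n)$ is the irreducible representation of $\GL(n)$ of highest weight $\nu$.
\item \textbf{Branching.} For $D'\le D$, the restriction of $[\nu]$ to $S_{D'}$ contains $[\mu]$ if and only if $\mu\subseteq\nu$.
\item \textbf{Transposition.} We have $[\nu]\ot\sgn\cong[\nu']$, where $\nu'$ is the transposed diagram.
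\item \textbf{Jucys--Murphy elements.} Let $S_k\subset S_{k+1}$ be the stabilizer of the letter $0$. Suppose that $\nu^+$ arises from $\nu$ by adding a box in row $a$ and column $b$. Then $\sum_{l=1}^k(0\,l)$ acts on $[\nu]\subseteq[\nu^+]$ as the scalar $b-a$.
\end{itemize}

We identify a polynomial $f$ of degree $D$ with the symmetric tensor $w\in V^{\ot D}$ such that $f(T)=(w,T^{\ot D})$, where $(\cdot,\cdot)$ is the standard bilinear pairing. Angle brackets denote the standard Hermitian inner product. We call the $D$ copies of $V$ \emph{slots}, and the $d$ tensor factors of a slot its \emph{legs}. Up to a nonzero constant, the derivative $\partial_yf$ is the contraction of one slot of $w$ with $y$.

For $\pi\in S_D$, let $\pi_i$ permute the $i$-th legs of the slots and fix all other legs. These operators are unitary, and they commute for different $i$. Symmetry of $w$ means that $\pi_1\cdots\pi_dw=w$. For $S\subseteq[D]$, let $P^i_S$ be the average of $\pi_i$ over all permutations $\pi$ of $S$, and put $P_S=P_S^1\cdots P_S^d$.

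\begin{lem}\label{lem:projector}
Let $S\subseteq[D]$ have $s$ elements.
\begin{enumerate}
\item We have $\partial_x^sf=0$ for all $x$ of rank one if and only if $P_Sw=0$.
\item We have $P_S^1\cdots P_S^{d-1}w=P_Sw$.
\end{enumerate}
\end{lem}

\begin{proof}
The tensors $x^{\ot s}$ with $x$ of rank one span $\bigotimes_i\Sym^s\CC^{n_i}$. This space is the image of $P_S$ on the slots in $S$, which gives the first claim. For the second, let $\pi$ be a permutation of $S$. Then $\pi_dw=\pi_1^{-1}\cdots\pi_{d-1}^{-1}w$, and $P_S^i$ absorbs $\pi_i^{-1}$. So $\pi_d$ fixes $P_S^1\cdots P_S^{d-1}w$.
\end{proof}

We say that $f$ has \emph{type} $\lambda=(\lambda^1,\dots,\lambda^d)$ and \emph{size} $D$ if, for each $i$, the tensor $w$ lies in the $[\lambda^i]$-isotypic component for the operators $\pi_i$. By Schur--Weyl duality, the decomposition into types is the isotypic decomposition for $G$. Thus a $G$-stable space of polynomials of degree $D$ is the direct sum of its components of the various types, and each nonzero component contains a highest weight vector.

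The highest weight vectors of type $\lambda$ are spanned by contractions of $T^{\ot D}$ with products of determinants, one for each column of each $\lambda^i$ \cite[Section~2.4]{BFGOWW18}. These determinants involve only a fixed set of $\ell(\lambda^i)$ coordinates of $\CC^{n_i}$. Hence a highest weight vector of type $\lambda$ is a polynomial on a subformat $\ell(\lambda^1)\times\dots\times\ell(\lambda^d)$.

Finally, let
\[
\cK_m=\{f:\ \partial_x^{m+1}f=0\text{ for all $x$ of rank one}\}.
\]
In each degree this is a $G$-stable linear space, and it is closed under taking derivatives. Its nonzero elements are the $f$ with $\rho(f)\le m$. We say that $\lambda$ \emph{occurs} in $\cK_m$ if $\cK_m$ contains a nonzero polynomial of type $\lambda$.

\subsection{Marginals in finite degree}\label{sec:marginals}

Let $X\in A\ot B$ be a unit vector with marginal $\varrho$ on $A$, and let $a\in A$. Exchanging $a$ with the $A$-part of $X$ has expectation $\ip a{\varrho a}\ge0$. Moreover, $\varrho$ has rank at most $\min(\dim A,\dim B)$. The next lemma is the version of these two facts for an arbitrary symmetric state.

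\begin{lem}[Marginals are almost positive]\label{lem:swap}
Let $H,A,B$ be finite-dimensional Hilbert spaces, and let
\[
u\in H\ot A\ot\Sym^k(A\ot B)\subseteq H\ot A\ot(A\ot B)^{\ot k}.
\]
Let $F_l$ exchange the separate copy of $A$ with the copy of $A$ in the $l$-th factor $A\ot B$. Then
\[
\sum_{l=1}^k\ip u{F_lu}\ge-\min(\dim A,\dim B)\,\norm u^2.
\]
\end{lem}

\begin{proof}
Let $S_k$ permute the last $k$ copies of $A$, and write $u=\sum_\nu u_\nu$ for the isotypic decomposition. On $\Sym^k(A\ot B)$, permuting the copies of $A$ by $\pi$ has the same effect as permuting the copies of $B$ by $\pi^{-1}$. Since $\pi$ and $\pi^{-1}$ are conjugate, the isotypic projectors for the two actions agree there. By Schur--Weyl duality, $u_\nu\ne0$ therefore forces $\ell(\nu)\le\min(\dim A,\dim B)$.

The operator $\sum_lF_l$ is the Jucys--Murphy element for $S_{k+1}$ acting on all $k+1$ copies of $A$. It is Hermitian and commutes with $S_k$. A box that can be added to $\nu$ lies in a row $a\le\ell(\nu)+1$ and a column $b\ge1$. So all eigenvalues on the $\nu$-isotypic component are at least $-\ell(\nu)$. Summing over $\nu$ proves the lemma.
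\end{proof}

\subsection{Trimming a highest weight}\label{sec:trim}

By differentiating, we can shrink one diagram in any way we like. We have no control over which boxes the other diagrams lose.

\begin{lem}[Trimming]\label{lem:trim}
Suppose that $\lambda$ occurs in $\cK_m$. Let $i\in[d]$, and let $\nu\subseteq\lambda^i$ be a partition. Then some type $\mu$ with $\mu^i=\nu$ and $\mu^j\subseteq\lambda^j$ for all $j$ occurs in $\cK_m$.
\end{lem}

\begin{proof}
We may take $i=1$. Let $f\in\cK_m$ be nonzero of type $\lambda$ and size $D$, with tensor $w$, and put $D'=|\nu|$. Let $U\subseteq(\CC^{n_1})^{\ot D}$ be the span of all contractions of $w$ along the legs $2,\dots,d$ of all slots. The space $U$ is nonzero. It is $S_D$-stable because $w$ is symmetric, so it is a direct sum of copies of $[\lambda^1]$.

Let $E_\nu$ be the $[\nu]$-isotypic projector for $S_{D'}$ acting on the first legs of the first $D'$ slots. By branching, $E_\nu U\ne0$, and hence $E_\nu w\ne0$. We can therefore contract the last $D-D'$ slots of $w$ with suitable vectors of $V$ to obtain a tensor $w'$ with $E_\nu w'\ne0$.

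The tensor $w'$ represents a derivative of $f$, so it lies in $\cK_m$. It has a nonzero component of some type $\mu$ with $\mu^1=\nu$, and this component also lies in $\cK_m$. Contracting the last slots commutes with the action of $S_{D'}$ on the $j$-th legs. So branching gives $\mu^j\subseteq\lambda^j$ for every $j$.
\end{proof}

\section{Analysis of Algorithm~\ref{alg:peel}}\label{sec:analysis}

\subsection{Peeling step}

In this subsection the format is arbitrary. For $I\subseteq[d]$ we write $n_I=\prod_{i\in I}n_i$, and $I^c=[d]\setminus I$.

\begin{prp}[Progress per step]\label{prp:first}
Let $f$ be a nonzero polynomial of degree $D\ge1$ on $\CC^{n_1}\ot\dots\ot\CC^{n_d}$, and let $m=\rho(f)$. Then
\[
D-m\le\sum_{\emptyset\ne I\subseteq[d-1]}m^{|I|}\min(n_I,n_{I^c}).
\]
In particular, for $d=3$,
\begin{equation}\label{eq:first3}
D\le m+m(n_1+n_2)+m^2n_3.
\end{equation}
\end{prp}

\begin{proof}
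Put $k=D-m$, which we may assume to be positive. Let $S=[m]$ and $u=P_Sw$. By Lemma~\ref{lem:projector}, $u\ne0$. The vector $u$ is symmetric in the last $k$ slots. It is also fixed by $\pi_i$ for every permutation $\pi$ of $S$ and every single $i$.

Fix a slot $l>m$ and let $S'=S\cup\{l\}$. We have $P_{S'}w=0$, since $m=\rho(f)$. Using $P_{S'}^iP_S^i=P_{S'}^i$ and the second part of Lemma~\ref{lem:projector}, we get
\[
P^1_{S'}\cdots P^{d-1}_{S'}\,u=P_S^d\,P^1_{S'}\cdots P^{d-1}_{S'}\,w=P_S^d\,P_{S'}w=0.
\]
Decomposing the permutations of $S'$ into cosets gives
\[
(m+1)P^i_{S'}=\Bigl(1+\sum_{s\in S}(s\,l)_i\Bigr)P_S^i.
\]
It follows that
\[
0=\Bigl\langle u,\ \prod_{i=1}^{d-1}\Bigl(1+\sum_{s\in S}(s\,l)_i\Bigr)u\Bigr\rangle.
\]

Expand the product. A typical term is $\prod_{i\in I}(s_i\,l)_i$ with $I\subseteq[d-1]$ and $s_i\in S$. It is conjugate to $F_{I,l}:=\prod_{i\in I}(1\,l)_i$ under $\prod_{i\in I}(1\,s_i)_i$, and the latter operator fixes $u$. So all $m^{|I|}$ terms belonging to $I$ have the same expectation, and
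\[
0=\norm u^2+\sum_{\emptyset\ne I\subseteq[d-1]}m^{|I|}\ip u{F_{I,l}\,u}.
\]

Now sum over the $k$ slots $l>m$. For each $I$, apply Lemma~\ref{lem:swap} with $A=\bigotimes_{i\in I}\CC^{n_i}$ and $B=\bigotimes_{i\in I^c}\CC^{n_i}$. The separate copy of $A$ consists of the legs $I$ of slot~$1$, and $H$ consists of all other legs of the slots in $S$. We obtain
\[
0\ge\Bigl(k-\sum_{\emptyset\ne I\subseteq[d-1]}m^{|I|}\min(n_I,n_{I^c})\Bigr)\norm u^2.
\]
This is the claimed inequality. For $d=3$, the three sets $I$ are $\{1\}$, $\{2\}$ and $\{1,2\}$.
\end{proof}

\subsection{Number of iterations}

The next lemma also holds in the symmetric case, with the same proof.

\begin{lem}\label{lem:potential}
Let $\psi\colon[0,\infty)\to\mathbb R$ be concave and differentiable on $(0,\infty)$, with $\psi(0)=0$. Suppose that
\[
\rho(f)\,\psi'(\deg f)\ge1
\]
for every nonconstant polynomial $f$ on $V$. Then every equation of degree $D$ for $\sigma_r$ satisfies $r<\psi(D)$.
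\end{lem}

\begin{proof}
Run Algorithm~\ref{alg:peel} on the equation $f$. An iteration that starts in degree $e$ and differentiates $m$ times lowers the potential by
\[
\psi(e)-\psi(e-m)\ge m\,\psi'(e)\ge1.
\]
The final degree is zero, so the number $s$ of iterations is at most $\psi(D)$. The nonzero constant $f_s$ is an iterated derivative of $f$ along $x_1,\dots,x_s$. Hence $f$ is not identically zero on the span of these tensors. That span lies in $\sigma_s$, so $r<s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general} for tensors}\label{sec:proofgeneral}

Let $f$ be nonconstant of degree $D$, and let $m=\rho(f)$. If $m\le n$, then
\begin{equation}\label{eq:terms}
m^in^{\min(i,d-i)}\le m^pn^q\qquad\text{for }1\le i\le d.
\end{equation}
Indeed, this is clear for $i\le q$. For $i\ge p$ the left-hand side is $m^pn^q(m/n)^{i-p}$. So Proposition~\ref{prp:first} gives $D\le2^{d-1}m^pn^q$ in this case. Since $d\le2p$, we conclude that
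\begin{equation}\label{eq:dichotomy}
m>n\qquad\text{or}\qquad D\le(30m)^pn^q.
\end{equation}
The constant $30$ is chosen so that \eqref{eq:dichotomy} also holds in the symmetric case.

Take $\psi(D)=D/n+60(n^qD^{p-1})^{1/p}$. This function is concave, and since $p\ge2$,
\[
\psi'(D)\ge\frac1n+30\Bigl(\frac{n^q}D\Bigr)^{1/p}.
\]
Either alternative in \eqref{eq:dichotomy} gives $m\psi'(D)\ge1$. The theorem follows from Lemma~\ref{lem:potential}.\qed

\section{A second progress bound in order three}\label{sec:columns}

Throughout this section, $V=\CC^n\ot\CC^n\ot\CC^n$ and $m\ge1$.

\subsection{Highest weights with few columns}

\begin{lem}\label{lem:columns}
Suppose that a type $\lambda$ of size $D$ occurs in $\cK_m$, and that each of its three diagrams has at most $c$ columns. Then $D\le3mc^2$.
\end{lem}

\begin{proof}
Assume that $D>3mc^2$. We first pass to an alternating function of $D$ points in $[c]^3$, and then look at an extreme point of its support.

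Let $w$ be a nonzero tensor of type $\lambda$ in $\cK_m$. It lies in $\bigotimes_i\bigl(S_{\lambda^i}(\CC^n)\ot[\lambda^i]\bigr)$. Applying a suitable linear functional to $\bigotimes_iS_{\lambda^i}(\CC^n)$ yields a nonzero vector
\[
v\in[\lambda^1]\ot[\lambda^2]\ot[\lambda^3].
\]
It is fixed by the diagonal action of $S_D$. By Lemma~\ref{lem:projector}, $P_Sv=0$ for every set $S$ of $m+1$ slots.

The transpose of $\lambda^i$ has at most $c$ rows. By transposition and Schur--Weyl duality, there are injective linear maps $\iota_i\colon[\lambda^i]\to(\CC^c)^{\ot D}$ with $\iota_i\pi=\sgn(\pi)\,\pi\iota_i$ for all $\pi\in S_D$. Regard $\omega=(\iota_1\ot\iota_2\ot\iota_3)v$ as a nonzero function of $D$ points $(x_s,y_s,z_s)\in[c]^3$. It has two properties.
\begin{enumerate}
\item It is alternating in the $D$ points, because $\sgn^3=\sgn$.
\item For every set $S$ of $m+1$ slots and every tuple of points,
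\begin{equation}\label{eq:alt}
\sum_{\alpha,\beta,\gamma}\sgn(\alpha\beta\gamma)\;\omega\bigl((x_{\alpha(s)},y_{\beta(s)},z_{\gamma(s)})_{s\in[D]}\bigr)=0.
\end{equation}
Here $\alpha,\beta,\gamma$ range over the permutations of $S$, extended by the identity on the other slots.
\end{enumerate}

Among the tuples on which $\omega$ does not vanish, choose one that minimizes
\[
\Phi=\sum_{s=1}^D(x_sy_s+y_sz_s+z_sx_s).
\]
Its $D$ points are distinct, by the first property. The cube $[c]^3$ is covered by at most $3c^2$ lines in direction $(1,1,1)$, since each such line through the cube contains a point of the cube with a coordinate equal to $1$. One of these lines contains $m+1$ of our points. Let $S$ be the set of their slots.

On $S$, each of the three coordinates takes distinct values, and the three are ordered in the same way. By the rearrangement inequality, the tuple in \eqref{eq:alt} has a strictly smaller value of $\Phi$ unless $\alpha=\beta=\gamma$. So all other terms of \eqref{eq:alt} vanish, by minimality. By the first property, each term with $\alpha=\beta=\gamma$ equals the value of $\omega$ on the chosen tuple. The sum is therefore $(m+1)!$ times a nonzero number, which contradicts \eqref{eq:alt}.
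\end{proof}

\subsection{General highest weights}

\begin{lem}\label{lem:rows}
Suppose that $\lambda$ occurs in $\cK_m$, and let $h\ge1$. Then the first $h$ rows of each $\lambda^i$ contain at most $m(2n+1)+m^2h$ boxes.
\end{lem}

\begin{proof}
By symmetry, let $i=3$. Let $\nu$ consist of the first $h$ rows of $\lambda^3$, and assume that it is nonempty. By Lemma~\ref{lem:trim}, a type $\mu$ with $\mu^3=\nu$ occurs in $\cK_m$. So $\cK_m$ contains a highest weight vector of type $\mu$. This is a nonzero polynomial of degree $|\nu|$ on a format $n\times n\times\ell(\nu)$, and its rank-one degree is at most $m$. The right-hand side of \eqref{eq:first3} increases with $m$ and with $n_3$, so $|\nu|\le m+2mn+m^2h$.
\end{proof}

\begin{prp}[Progress per step, second version]\label{prp:second}
Let $f$ be a nonzero polynomial of degree $D\ge1$ on $\CC^n\ot\CC^n\ot\CC^n$, and let $m=\rho(f)$. Then
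\[
D\le12mn+18m^5.
\]
\end{prp}

\begin{proof}
Set
\[
h=\Bigl\lceil\frac{2n+1}m\Bigr\rceil,\qquad b=m(2n+1)+m^2h,\qquad c=2m^2.
\]
From $2n+1\le mh\le2n+m$ we get $b\le ch$ and $b\le4mn+m+m^2$.

Consider any diagram of any type that occurs in $\cK_m$. By Lemma~\ref{lem:rows}, its first $h$ rows contain at most $b\le ch$ boxes. So row $h$, and every later row, has length at most $c$. All boxes outside the first $c$ columns therefore lie in the first $h$ rows, and there are at most $b$ of them.

Since $f\in\cK_m$, some type of size $D$ occurs in $\cK_m$. Apply Lemma~\ref{lem:trim} three times, cutting down the first, the second and the third diagram in turn to its first $c$ columns. Each application lowers the size by at most $b$, and none of them enlarges a diagram. We arrive at a type of size at least $D-3b$ that occurs in $\cK_m$ and whose diagrams all have at most $c$ columns. By Lemma~\ref{lem:columns},
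\[
D\le3b+3mc^2\le12mn+3m+3m^2+12m^5\le12mn+18m^5.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:three}}

Let $f$ be nonconstant of degree $D$, and let $m=\rho(f)$.

By \eqref{eq:first3}, $D\le m+2mn+m^2n\le4m^2n$. For $\psi(D)=4\sqrt{nD}$ this says that $m\psi'(D)=2m\sqrt{n/D}\ge1$. Lemma~\ref{lem:potential} gives the first inequality in \eqref{eq:three}.

For the second, take $\psi(D)=25n\ln(1+D/n)+3D^{4/5}$. This function is concave, with
\[
\psi'(D)=\frac{25n}{n+D}+\frac{12}5\,D^{-1/5}.
\]
By Proposition~\ref{prp:second}, $D\le24mn$ or $D\le36m^5$. In the first case $n+D\le25mn$. In the second case $D^{1/5}\le36^{1/5}m<\frac{12}5m$. In both cases $m\psi'(D)\ge1$, and Lemma~\ref{lem:potential} applies.

Finally, let $n\ge2$, $r\ge100\,n\ln n$ and $D=\delta(r)$. Note that $r<n^2$, since $\sigma_{n^2}=V$. If $D\ge n^3-n$, then $D\ge(n^2/6)^{5/4}\ge(r/6)^{5/4}$. Otherwise $25n\ln(1+D/n)<50n\ln n\le r/2$. Then \eqref{eq:three} gives $3D^{4/5}>r/2$, that is, $D>(r/6)^{5/4}$.\qed

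\section{Degree upper bound and consequences}\label{sec:upper}

The following count works in the same way for tensors and in the symmetric case.

\begin{lem}[cf.~\cite{KV22}]\label{lem:count}
If $1\le r\le(1-\eps)r_*$, then $\delta(r)\le K\dim V$, where $K=\lceil e^{(d+1)/\eps}\rceil$.
\end{lem}

\begin{proof}
The variety $\sigma_r$ is the closure of the image of a homogeneous map $\CC^M\to V$ of degree $d$. Here $M=dnr$ for tensors, and $M=nr$ in the symmetric case. In both cases $M\le(1-\eps)\dim V$. Put $L=\dim V-1\ge1$ and $j=M-1$, so that $j\le(1-\eps)L$.

The polynomials of degree $KL$ on $V$ form a space of dimension
\[
\binom{KL+L}{L}\ge(K+1)^L>K^L.
\]
Their pullbacks lie in a space of dimension $\binom{dKL+j}j$. By the binomial theorem,
\[
\binom{dKL+j}j\le\Bigl(1+\frac1K\Bigr)^{dKL+j}K^j\le e^{(d+1)L}K^{(1-\eps)L}\le K^L.
\]
So some nonzero polynomial of degree $KL$ has pullback zero.
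\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We write $r_*(n)$ to show the dependence on $n$. In both cases $r_*(n)\ge n^{d-1}/d!$.

For the upper bound, let $n'\le n$ be the least positive integer with $r\le(1-\eps)r_*(n')$. Then $n'=O(r^{1/(d-1)})$. By Lemma~\ref{lem:count}, there is an equation of degree at most $K(n')^d=O(r^{d/(d-1)})$ for side length $n'$. The coordinate projection from side length $n$ to side length $n'$ is surjective and does not increase rank. So this is also an equation for side length $n$. As $r\le r_*\le n^{d-1}$, its degree is $O(n^d)$.

For the lower bound, let $r\ge\eps r_*$ and write $\delta(r)=\theta n^d$. Theorem~\ref{thm:general} and $p+q=d$ give
\[
\frac{\eps}{d!}\,n^{d-1}\le r<\bigl(\theta+60\,\theta^{1-1/p}\bigr)n^{d-1}.
\]
If $\theta\le1$, the bracket is at most $61\sqrt\theta$. Hence in all cases $\theta>\bigl(\eps/(61\,d!)\bigr)^2$.
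\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Insert $D\le Cr$ and $n\ge2C$ into Theorem~\ref{thm:general}. This gives $r/2<60\,(n^q(Cr)^{p-1})^{1/p}$, which rearranges to the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gct}]
By Theorem~\ref{thm:three}, the restriction map $\CC[V]_D\to\CC[\sigma_r]_D$ is an isomorphism. The multiplicities in $\CC[V]_D$ are the Kronecker coefficients, and $\CC[\overline{G\cdot T}]_D$ is a quotient of $\CC[V]_D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:test}]
The measurement operator for rejection is positive semidefinite, so it annihilates $T^{\ot D}$ for every $T$ of rank at most $r$. These vectors span $\Sym^DV$, since a linear form vanishing on all of them would be an equation of degree $D$. So the operator annihilates $T^{\ot D}$ for every $T\in V$.
\end{proof}

\section{Extension to Waring rank}\label{sec:sym}

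It remains to prove Theorem~\ref{thm:general} in the symmetric case. Let $V=\Sym^d\CC^n\subseteq(\CC^n)^{\ot d}$. A polynomial $f$ of degree $D$ is now a tensor $w\in\Sym^DV$, and the $d$ legs within each slot are interchangeable.

For $S\subseteq[D]$, let $Q_S$ be the average over all permutations of the $d|S|$ legs of the slots in $S$. The powers $a^{\ot d|S|}$ span $\Sym^{d|S|}\CC^n$. So $\partial_x^{|S|}f=0$ for all $x=a^{\ot d}$ if and only if $Q_Sw=0$.

\begin{prp}[Progress per step, symmetric case]\label{prp:sym}
Let $f$ be a nonzero polynomial of degree $D\ge1$ on $\Sym^d\CC^n$, and let $m=\rho(f)$. Then
\[
D-m\le\sum_{i=1}^d\binom di\binom{dm}i\,n^{\min(i,d-i)}.
\]
\end{prp}

\begin{proof}
We may assume that $k=D-m$ is positive. Let $S=[m]$ and $u=Q_Sw\ne0$. For each slot $l>m$ we have $Q_{S\cup\{l\}}u=Q_{S\cup\{l\}}w=0$.

The vector $u$ is fixed by the subgroup $\Gamma=S_{dm}\times S_d$ of $S_{dm+d}$, which permutes the legs of $S$ and the legs of $l$ separately. The double cosets of $\Gamma$ are indexed by the number $i\in\{0,\dots,d\}$ of legs that leave slot $l$. The $i$-th double coset has $|\Gamma|\binom di\binom{dm}i$ elements. It contains the operator $F_{i,l}$ that exchanges the first $i$ legs of slot $1$ with the first $i$ legs of slot $l$. So $\ip u{Q_{S\cup\{l\}}u}=0$ becomes
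\[
0=\norm u^2+\sum_{i=1}^d\binom di\binom{dm}i\ip u{F_{i,l}\,u}.
\]
Sum over the $k$ slots $l>m$, and apply Lemma~\ref{lem:swap} with $A=(\CC^n)^{\ot i}$ and $B=(\CC^n)^{\ot(d-i)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general} in the symmetric case]
We have $\binom{dm}i\le(dm)^i/i!\le e^dm^i$. If $m\le n$, then Proposition~\ref{prp:sym} and \eqref{eq:terms} give
\[
D\le m+(2^d-1)e^dm^pn^q\le(2e)^dm^pn^q\le(30m)^pn^q,
\]
because $d\le2p$ and $(2e)^2<30$. Thus \eqref{eq:dichotomy} holds, and the rest of Section~\ref{sec:proofgeneral} applies unchanged.
\end{proof}

\end{document}
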